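\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{setup*}{Main Setup}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\Orth}{\mathrm O}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\title[Ricci flat manifolds with large fundamental group]{Ricci flat manifolds with large fundamental group: black hole lattices, Kasner ends and universal cover}
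\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Bieberbach group of rank $1\le k\le n-3$ is the fundamental group of a complete Ricci flat $n$-manifold with bounded curvature and restricted holonomy $\mathrm{SO}(n)$. The range is optimal, since a larger rank forces flatness. In particular, the splitting theorem known for $b_1\ge n-2$ fails at $b_1=n-3$ for Ricci flat metrics in every dimension $n\ge4$. The universal covers have infinite topological type. They are the Riemannian forms of static vacuum black holes placed at the points of an arbitrary lattice of rank $k$. When $k=n-3$ the metrics have a Kasner end, whose exponents we compute to leading order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Ricci flat metrics and fundamental groups: an overview}
Let $(M,g)$ be a compact Ricci flat manifold of dimension $n$. By the theorems of Bochner and of Cheeger--Gromoll \cite{CG}, the infinite part of its fundamental group comes from a flat factor:
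\begin{enumerate}
\item \emph{One-forms:} every class in $H^1(M,\R)$ has a parallel representative.
\item \emph{Splitting:} $\pi_1(M)$ contains some $\Z^k$ with finite index, and the universal cover is isometric to $\R^k\times N$ with $N$ compact.
\item \emph{Holonomy:} if the universal cover is irreducible, then $\pi_1(M)$ is finite.
\end{enumerate}
For complete non-compact manifolds, one would like to know how large the fundamental group must be before a flat factor appears. The problem has been approached from two sides.

\medskip

On one side there are rigidity theorems, which only require $\Ric\ge0$. An open manifold with $\Ric\geq 0$ has $b_1\le n-1$ by Anderson \cite{And90}, and it is flat in case of equality by Ye \cite{Ye}. If $b_1=n-2$ and the sectional curvature is bounded above, then the universal cover splits isometrically as $\R^{n-2}\times N^2$ \cite{And90}; see also the discussion of \cite[Question~1.6]{PY}. For Betti number rigidity without a curvature bound we refer to the recent work of Cucinotta, Magnabosco and Semola \cite{CMS}. At the next value $b_1=n-3$, Nabonnand \cite{Nab} and B\'erard-Bergery \cite{BB} found metrics of positive Ricci curvature on $T^{n-3}\times\R^3$. These use the flexibility of an inequality and say nothing about the equation $\Ric=0$.

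\medskip

On the other side there are Ricci flat examples. Myers \cite{Mye} and Korotkin--Nicolai \cite{KN} superposed a periodic row of four-dimensional Schwarzschild black holes. The Riemannian form of their solution has a quotient with fundamental group $\Z$ and a Kasner end. Khuri, Weinstein and Yamada \cite{KWY}, and then the same authors with Reiris \cite{KRWY}, obtained analogues in higher dimensions, confirming a conjecture of Myers. All these metrics have cohomogeneity two under a torus action, and they are periodic along the boundary line of the orbit space. The method therefore produces a single period. In K\"ahler geometry, the complete Calabi--Yau manifolds of Collins and Li \cite{CL} have $b_1=1$, and the generalizations considered in \cite{CTY} have $b_1$ less than half the real dimension.

One can reach $b_1=n-3$ by multiplying the four-dimensional example by a flat torus. As far as we know, it was open for every $n\ge5$ whether this value can be reached without a flat factor.

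\subsection{Main results}
We have two aims.
\begin{itemize}
\item Determine, in each dimension, which Bieberbach groups are fundamental groups of complete Ricci flat manifolds with bounded curvature and no local flat factor.
\item Construct static vacuum black holes which are periodic in several directions, up to the critical case where only two spatial directions are not periodic.
\end{itemize}
A Bieberbach group of rank $k$ is the fundamental group of a closed flat $k$-manifold.

\begin{bigthm}\label{thm A}
Let $\Gamma$ be a Bieberbach group of rank $k\ge1$ and let $n\ge k+3$. There is a complete Ricci flat $n$-manifold $M_\Gamma$ with bounded curvature and $\pi_1(M_\Gamma)\simeq\Gamma$ such that:
\begin{enumerate}
\item {\bf [Holonomy]} The restricted holonomy group is $\mathrm{SO}(n)$. In particular, the universal cover is irreducible and contains no line.
\item {\bf [Universal cover]} The homology groups of the universal cover in degrees $2$ and $n-2$ have infinite rank.
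\end{enumerate}
Conversely, if $n\le k+2$, a complete Ricci flat $n$-manifold with bounded curvature and fundamental group $\Gamma$ is flat.
\end{bigthm}

The converse is a direct consequence of the rigidity theorems recalled above. The new part is existence, and its main case is $\Gamma=\Z^{n-3}$.

\smallskip
{\bf A.1.} The transition is abrupt. At rank $n-2$ the metric is flat, whereas at rank $n-3$ the holonomy can be as large as possible.

\smallskip
{\bf A.2.} The homology is detected by the horizons of the black holes, which are $(n-2)$-spheres, and by $2$-spheres joining them.

\medskip

Theorem~\ref{thm A} follows from a gluing construction. Let $\Lambda\subset\R^k$ be a lattice, rescaled so that its non-zero vectors have length greater than $2$. Put $T=\R^k/\Lambda$ and $m=n-1-k$, and let $F\subset\Orth(k)$ be the finite group of linear isometries preserving $\Lambda$. We write $(t,y,z)$ for points of $S^1\times T\times\R^m$ and set $\rho=|z|$. Let $M$ be obtained from this product by surgery along the circle $S^1\times\{0\}$, so that $S^1\times D^{n-1}$ is replaced by $D^2\times S^{n-2}$. We call $\{0\}\times S^{n-2}$ the horizon.

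\begin{bigthm}\label{thm B}
Assume $1\le k\le n-3$. For every small $\ep>0$, the manifold $M$ carries a complete Ricci flat metric $g_\ep$, invariant under $\Orth(2)\times F\times\Orth(m)$, with the following properties. Here $t$ has period $4\pi\ep/(n-3)$.
\begin{enumerate}
\item As $\ep\to0$, the metrics $\ep^{-2}g_\ep$ based at the horizon converge in $C^2_{\rm loc}$ to the Riemannian Schwarzschild--Tangherlini metric with horizon radius $1$.
\item If $k<n-3$, then $g_\ep$ is asymptotic to $g_\infty=dt^2+|dy|^2+|dz|^2$.
\item If $k=n-3$, then $g_\ep$ is asymptotic to a Kasner metric
\[
g_\infty=d\rho^2+e^{2c}\rho^{2p_0}d\theta^2+\rho^{2q}dt^2+\langle\rho^{2P}dy,dy\rangle ,
\]
where $z=\rho e^{i\theta}$, $P$ is a symmetric matrix and $p_0+q+\tr P=p_0^2+q^2+\tr P^2=1$. Moreover,
\[
(P,q,c)=\frac{|S^{n-2}|}{4\pi|T|}\,\ep^{n-3}\,\big(-\mathrm{Id},\,n-3,\,-1\big)+o(\ep^{n-3}).
\]
\end{enumerate}
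Here $|\cdot|$ denotes volume, and asymptotic means that $|\nabla^j(g_\ep-g_\infty)|=O(\rho^{-j-\frac14})$ for $j\le2$, with respect to $g_\infty$.
\end{bigthm}

{\bf B.1.} In Lorentzian signature, the universal cover is a static vacuum spacetime with one spherical non-degenerate horizon for each point of $\Lambda$, cf.\ Remark~\ref{rem lorentz}. We only treat black holes which are small compared with the lattice. Anderson \cite{And92} used surgery with the Schwarzschild metric along short circles to produce almost Ricci flat metrics.

\smallskip
{\bf B.2.} For $k=1$ these are small localized Kaluza--Klein black holes, which have been studied by formal expansions \cite{GK,Har} and numerically \cite{KW}. This is the easier case, and the proof covers it with no extra work.

\smallskip
{\bf B.3.} The volume growth is quadratic. Since $P$ is negative definite, all loops of $T$ shrink at infinity, so no non-trivial free homotopy class contains a shortest loop.

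The difficulty in this case is that $T\times\R^2$ is parabolic. The field of the black hole grows logarithmically, and the solution does not stay close to the flat metric, however small $\ep$ is. The geometry of the end must be one of the unknowns. The Kasner family has one parameter fewer than there are obstructions, so we enlarge it to a family of steady solitons. We then solve a soliton equation on $M$, and the maximum principle shows that the soliton is Ricci flat.

\section{Preliminaries}

\begin{setup*}
We fix $n\ge4$, $1\le k\le n-3$ and $\Lambda,T,F,m,M$ as in the introduction. We set
\[
\nu=n-3,\qquad \eta=\ep^\nu,\qquad \alpha=\tfrac14,\qquad G=\Orth(2)\times F\times\Orth(m),
\]
where $\Orth(2)$ acts on the circle with coordinate $t\in\R/(4\pi\ep/\nu)\Z$. We write $x=(y,z)$ for points of $\Sigma=T\times\R^m$, $r$ for the distance to $0\in\Sigma$, and $g_0=dt^2+|dx|^2$.
\end{setup*}

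The group $G$ contains the inversion $x\mapsto-x$. Since $\alpha<\nu=\dim\Sigma-2$, a harmonic function on a punctured ball of $\R^{n-1}$ which is $O(r^{-\alpha})$ extends across the puncture. Our sign convention is $\Delta=-\nabla^*\nabla$.

\subsection{The Bianchi gauge}
Let $\delta^*\xi$ be the symmetrized covariant derivative of a one-form $\xi$. For a symmetric $2$-tensor $h$, put $\beta h=-\dv h+\frac12d\tr h$, and let $\Delta_Lh=\nabla^*\nabla h+\Rm*h$ be the Lichnerowicz Laplacian. We use the standard identities \cite[Chapter~1]{Bes}
\begin{equation}\label{identities}
d\Ric(h)=\tfrac12\Delta_Lh-\delta^*\beta h,\qquad \beta\Ric=0,\qquad 2\beta\delta^*\xi=\nabla^*\nabla\xi-\Ric(\xi).
\end{equation}
The next lemma is known, see \cite[Theorem~4.3]{PW} and \cite[Section~2.1]{FLW}.

\begin{lem}\label{no soliton}
Let $(N,g)$ be connected and non-compact, and suppose that $\Ric+\delta^*\xi=0$ for a one-form $\xi$ tending to zero at infinity. Then $\xi=0$.
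\end{lem}

\begin{proof}
By \eqref{identities}, $\nabla^*\nabla\xi=\Ric(\xi)$. Since $\Ric(\xi,\xi)=-\frac12\langle\xi,d|\xi|^2\rangle$, we get
\[
\Delta|\xi|^2-\langle\xi,d|\xi|^2\rangle=2|\nabla\xi|^2\ge0 .
\]
By the strong maximum principle, $|\xi|^2$ has no positive maximum.
\end{proof}

\subsection{Kasner solitons}\label{sec kasner}
Suppose $m=2$. Let $\cA$ be the space of triples $a=(P,q,c)$, where $q,c\in\R$ and $P$ is a symmetric endomorphism of $\R^k$ commuting with $F$. We identify $a$ with the tensor
\begin{equation}\label{identification}
\langle P\,dy,dy\rangle+q\,dt^2+c\,|dz|^2 .
\end{equation}
Thus $\cA$ is the space of $G$-invariant symmetric $2$-tensors which are parallel for $g_0$. For small $a$, define
\[
p_0=(1-q^2-\tr P^2)^{1/2},\qquad b=p_0+q+\tr P-1,
\]
\[
g^a=d\rho^2+e^{2c}\rho^{2p_0}d\theta^2+\rho^{2q}dt^2+\langle\rho^{2P}dy,dy\rangle .
\]
For $a=0$ this is $g_0$. These metrics are the Riemannian versions of Mueller's rolling radii solutions \cite{Mue}.

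\begin{lem}\label{kasner}
We have $\Ric(g^a)+\delta^*(b\,d\rho/\rho)=0$.
\end{lem}

\begin{proof}
After a linear change of coordinates, $g^a=d\rho^2+\sum_i\rho^{2p_i}dx_i^2$ with $\sum p_i^2=1$ and $\sum p_i=1+b$. In the associated orthonormal frame, $\Ric$ is diagonal with entries $b\rho^{-2}$ and $-bp_i\rho^{-2}$. The tensor $\Hess\log\rho$ is diagonal with entries $-\rho^{-2}$ and $p_i\rho^{-2}$.
\end{proof}

When $m\ge3$ we set $\cA=\{0\}$, $g^a=g_0$ and $b=0$, so that both cases can be treated together.

\section{Case of a single black hole}

Put $\ell=n-2=\nu+1$ and let $\sigma$ be the round metric on $S^\ell$. The Riemannian Schwarzschild--Tangherlini metric on $S=\R^2\times S^\ell$ is
\[
g_S=V^2d\tau^2+V^{-2}dr^2+r^2\sigma,\qquad V^2=1-r^{-\nu},\qquad r\ge1,\quad \tau\in\R/(4\pi/\nu)\Z .
\]
It is smooth, complete and Ricci flat, and $|\nabla^j\Rm|=O(r^{-\nu-2-j})$. Let $u$ be the distance to the horizon $\{r=1\}$, and let a prime denote $\partial_u$. Then
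\begin{equation}\label{schw}
g_S=du^2+V^2d\tau^2+r^2\sigma,\qquad r'=V,\qquad V'=\tfrac\nu2\,r^{-\nu-1}.
\end{equation}

The following statement is a form of the perturbative uniqueness of static black holes, established by separation of variables in \cite{IK,Kod}. We give a direct proof under the weak decay assumption that we need. It uses $V$ as a coordinate, following Israel \cite{Isr}. The scalar equation \eqref{lapse} below is a linearized counterpart of the Bochner identity of Agostiniani and Mazzieri \cite{AM}.

\begin{prop}\label{nondeg}
Let $h$ be a symmetric $2$-tensor on $S$ with $\Delta_Lh=0$ and $|h|=O(r^{-\alpha})$. If $h$ is invariant under $\Orth(2)$ and under the antipodal map of $S^\ell$, then $h=0$.
\end{prop}

\begin{proof}
Elliptic estimates at scale $r$, applied after unwrapping the circle, give $|\nabla^jh|=O(r^{-\alpha-j})$. By \eqref{identities}, $\nabla^*\nabla\beta h=\beta\Delta_Lh=0$. Thus $|\beta h|^2$ is subharmonic and tends to zero. It follows that $\beta h=0$ and $d\Ric(h)=0$.

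\medskip
{\bf Step 1.} \emph{Change of gauge.}

\smallskip\noindent
By $\Orth(2)$-invariance,
\[
h=2A\,V^2d\tau^2+2B\,du^2+2\,du\cdot\vartheta+r^2\kappa_h ,
\]
where the functions $A,B$, the one-form $\vartheta$ and the tensor $\kappa_h$ live on $S^\ell$ and depend on $u$. Smoothness at the horizon implies that $A,B,\kappa_h$ are even in $u$, that $\vartheta$ is odd, and that $A=B$ at $u=0$. For $X=f\partial_u+Y$ with $Y$ tangent to the spheres,
\[
\mathcal L_Xg_S=2fVV'd\tau^2+2f'du^2+2\,du\cdot\big(d_{S^\ell}f+r^2\sigma(Y',\cdot)\big)+2frr'\sigma+r^2\mathcal L_Y\sigma .
\]
Take $f=AV/V'$, and define $Y$ by $Y(0)=0$ and $d_{S^\ell}f+r^2\sigma(Y',\cdot)=\vartheta$. Then $f$ is odd and $Y$ is even, so $X$ is smooth on $S$. We obtain
\begin{equation}\label{israel}
h-\mathcal L_Xg_S=2\varphi\,du^2+r^2\kappa,\qquad \varphi=B-f',\qquad \kappa=\kappa_h-\tfrac{2fr'}r\sigma-\mathcal L_Y\sigma .
\end{equation}
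At $u=0$ we have $f'=A$, hence $\varphi=0$. By \eqref{schw}, $\varphi=O(r^{\nu-\alpha})$ at infinity.

\medskip
{\bf Step 2.} \emph{The function $\varphi$ vanishes.}

\smallskip\noindent
For a metric $N^2du^2+\gamma_u$ with shape operator $K=\frac1{2N}\gamma^{-1}\gamma'$, the equation $\Ric=0$ reads
\begin{align}
N^{-1}K'+(\tr K)K+N^{-1}\Hess N&=\Ric_\gamma,\label{tang}\\
N^{-1}(\tr K)'+|K|^2+N^{-1}\Delta_\gamma N&=0,\label{norm}\\
\dv K-d\tr K&=0,\label{cod}
\end{align}
where \eqref{tang} is an identity of endomorphisms. Set $v=V'/V$, $w=r'/r$ and $H=v+\ell w$. For $g_S$, the operator $K$ equals $v$ on the circle and $w$ on the sphere, and
\[
v'+Hv=0,\qquad H'+v^2+\ell w^2=0 .
\]
The tensor \eqref{israel} solves the linearized equations. It changes $N$ by $\varphi$. It changes $K$ by $-v\varphi$ on the circle and by $\frac12\kappa'-w\varphi\,\mathrm{Id}$ on the sphere. So it changes $\tr K$ by $\psi-H\varphi$, where $\psi=\frac12\tr_\sigma\kappa'$.

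The circle component of \eqref{tang} linearizes to
\[
v(\psi-\varphi')-2\varphi(v'+Hv)=0,
\]
so that $\psi=\varphi'$. Equation \eqref{norm} linearizes to
\[
\psi'-H\varphi'+2w\psi-2\varphi(H'+v^2+\ell w^2)+r^{-2}\Delta_\sigma\varphi=0 .
\]
Therefore
\begin{equation}\label{lapse}
\varphi''-\big(v+(\nu-1)w\big)\varphi'+r^{-2}\Delta_\sigma\varphi=0\qquad\text{for }u>0 .
\end{equation}
The function $r^\nu$ also solves \eqref{lapse}, because $(r^\nu)'=\nu Vr^{\nu-1}$. For each $e>0$, the solutions $\pm\varphi-er^\nu$ are negative at $u=0$ and near infinity. By the maximum principle they are nonpositive everywhere. Letting $e\to0$ gives $\varphi=0$.

\medskip
{\bf Step 3.} \emph{The tensor $h$ is a Lie derivative.}

\smallskip\noindent
We now have $\tr_\sigma\kappa'=2\psi=0$, and \eqref{cod} gives $\dv_\sigma\kappa'=0$. So $\kappa'$ is transverse traceless. Recall that the $L^2$-orthogonal complement of the transverse traceless tensors consists of the tensors $\mathcal L_Z\sigma+f_0\sigma$ \cite[Chapter~4]{Bes}. Thus
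\[
\kappa=\kappa_0+\kappa_1(u),\qquad \kappa_0=\mathcal L_Z\sigma+f_0\sigma,
\]
where $\kappa_0$ is independent of $u$ and $\kappa_1$ is transverse traceless. By \eqref{israel}, $\kappa_1$ is also the transverse traceless part of $\kappa_h$. Hence $\|\kappa_1(u)\|_{L^2(\sigma)}\to0$ as $u\to\infty$.

The sphere component of \eqref{tang} linearizes to
\[
\kappa''+H\kappa'=2r^{-2}\mathcal E(\kappa),\qquad \mathcal E(\kappa):=d\Ric_\sigma(\kappa)-(\ell-1)\kappa .
\]
Here $2\mathcal E(\kappa_1)=(\nabla^*\nabla+2)\kappa_1$ is transverse traceless, while
\[
2\mathcal E(\kappa_0)=-(\ell-2)\Hess f_0-\big(\Delta_\sigma f_0+2(\ell-1)f_0\big)\sigma
\]
is orthogonal to such tensors. The equation therefore splits into
\[
\mathcal E(\kappa_0)=0,\qquad \kappa_1''+H\kappa_1'=r^{-2}(\nabla^*\nabla+2)\kappa_1 .
\]
By the second equation, $I=\|\kappa_1\|^2_{L^2(\sigma)}$ satisfies $(Vr^\ell I')'\ge0$. As $V(0)=0$, the function $I$ is nondecreasing. It tends to zero, so $\kappa_1=0$. The trace of the first equation is $\Delta_\sigma f_0=-\ell f_0$. So $f_0$ is a first spherical harmonic, $f_0\sigma=-\Hess f_0$, and $\kappa_0$ is a Lie derivative of $\sigma$.

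After modifying $X$ by a vector field of $S^\ell$, we have $h=\mathcal L_Xg_S$. The field $X$ is $\Orth(2)$-invariant, and by averaging we make it invariant under the antipodal map.

\medskip
{\bf Step 4.} \emph{The field $X$ is Killing.}

\smallskip\noindent
From $\beta h=0$ we get $\nabla^*\nabla X=0$. Commuting derivatives gives $\nabla^2X=\Rm*X+\nabla h*g_S$, hence
\[
|\nabla^2X|\le Cr^{-3}|X|+Cr^{-1-\alpha}.
\]
Gronwall's lemma along radial geodesics shows that $\nabla X$ is bounded. Then $X=O(r)$ and $\nabla^2X=O(r^{-1-\alpha})$.

Since $X$ has no $\tau$ component, on $\{r>2\}$ it is a vector field $(X^i)$ on the exterior of a ball in $\R^{n-1}$. In these coordinates $g_S$ differs from the flat metric by $O(r^{-\nu})$, with corresponding bounds on derivatives. Thus $\partial^2X^i=O(r^{-1-\alpha})$, and $\partial X=\Omega+O(r^{-\alpha})$ for a constant matrix $\Omega$. This matrix is skew, because $h$ tends to zero. The rotation $\Omega x$ is a Killing field of $g_S$ with the same invariance as $X$, so we may subtract it.

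Now $\partial^jX^i=O(r^{1-\alpha-j})$ for $j\le2$. The equation $\nabla^*\nabla X=0$ shows that the Euclidean Laplacian of $X^i$ is $O(r^{-2-\alpha})$. Extend $X^i$ to $\R^{n-1}$ by a cutoff. The Newtonian potential of its Laplacian is $O(r^{-\alpha})$, and a harmonic function of sublinear growth is constant. So $X^i$ tends to a constant at infinity. This constant is zero, since $X^i(-x)=-X^i(x)$. The subharmonic function $|X|^2$ then vanishes, and so does $h$.
\end{proof}

\section{Case of a lattice}

We return to the Main Setup. All tensors on $M$ in this section are $G$-invariant. Constants denoted by $C$ depend only on $n$ and $\Lambda$.

\subsection{The approximate solution}
Rescaling $g_S$ by $\ep^2$ and putting $t=\ep\tau$ gives
\[
g_{S,\ep}=(1-\eta r^{-\nu})dt^2+(1-\eta r^{-\nu})^{-1}dr^2+r^2\sigma,\qquad r\ge\ep .
\]
We realize $M$ as $S^1\times\{x\in\Sigma:r\ge\ep\}$ with the circles over $\{r=\ep\}$ collapsed, and with the smooth structure of $S$ near the horizon.

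Let $\chi_1(r)$ be a cutoff equal to $1$ for $r\le\frac12$ and to $0$ for $r\ge1$. Let $\chi_2(\rho)$ be equal to $0$ for $\rho\le1$ and to $1$ for $\rho\ge2$. For small $\ep$ and small $a\in\cA$, define
\[
\bar g=g_0+\chi_1(g_{S,\ep}-g_0)+\chi_2(g^a-g_0),\qquad \zeta=b\,\chi_2\frac{d\rho}\rho,\qquad E=\Ric(\bar g)+\delta_{\bar g}^*\zeta .
\]
By Lemma~\ref{kasner}, $E$ is supported in $\{\frac12\le r\le1\}\cup\{1\le\rho\le2\}$. Its components in the coordinates $(t,x)$ are smooth functions of $(x,\eta,a)$ which vanish when $(\eta,a)=0$.

We will solve $\Phi(h)=0$, where
\[
\Phi(h)=\Ric(\bar g+h)+\delta^*_{\bar g+h}\big(\zeta+\beta_{\bar g}h\big)=E+Lh+Q(h).
\]
Here $L$ is the linearization at $0$. By \eqref{identities}, $Lh=\frac12\Delta_Lh+\zeta*\nabla h$.

\medskip

Fix a smooth invariant function $s$ which equals $r$ for $r\le\frac12$, equals $\rho$ for $\rho\ge2$, and lies between $\frac12$ and $2$ elsewhere. Thus $s\ge\ep$ and $|ds|\le C$. Uniformly in $\ep$ and $a$,
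\[
|\nabla^j\Rm(\bar g)|\le C_js^{-2-j},\qquad |\nabla^j\zeta|\le C_j|a|s^{-1-j}.
\]
So there is $c_0>0$ such that, at each point $p$, the exponential map is a local diffeomorphism on the ball of radius $c_0s(p)$, and the pulled back metric is uniformly controlled at that scale.

Given a tensor $h$, pull it back to this ball and take its components in normal coordinates. Regard them as functions on the unit ball by a dilation, and call $|h|_{j;p}$ their $C^{j,1/2}$ norm. We set
\[
\|h\|_{j,\omega}=\sup_p\,s(p)^\omega|h|_{j;p}.
\]
We use the same norms on the compact manifold $M_R=\{\rho\le R\}$, restricting each ball to the preimage of $M_R$. The boundary is uniformly controlled at scale $R$. Hence the Schauder estimates give, for $h$ vanishing on $\partial M_R$,
\begin{equation}\label{schauder}
\|h\|_{2,\alpha}\le C\big(\|Lh\|_{0,\alpha+2}+\sup s^\alpha|h|\big).
\end{equation}
No lower bound on the injectivity radius is involved. We also have
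\begin{equation}\label{error}
\|E\|_{0,\alpha+2}\le C(\eta+|a|),\qquad \|h\|_{2,0}\le\ep^{-\alpha}\|h\|_{2,\alpha}.
\end{equation}
In the rescaled charts, $Q$ is a smooth function of the $2$-jet of $h$ which vanishes to second order. So, as long as $\|h\|_{2,0}$ and $\|h'\|_{2,0}$ are small,
\begin{equation}\label{quadratic}
\|Q(h)-Q(h')\|_{0,\alpha+2}\le C\ep^{-\alpha}\big(\|h\|_{2,\alpha}+\|h'\|_{2,\alpha}\big)\|h-h'\|_{2,\alpha}.
\end{equation}

\subsection{The linear problem}
When $m=2$, we can only invert $L$ on decaying tensors modulo a copy of $\cA$. Fix a smooth function $\chi_0(\rho)$ supported in $\{1<\rho<2\}$ with $\int_\Sigma\chi_0\,dx=1$. For $\lambda\in\cA$, we view $\chi_0\lambda$ as a tensor on $M$ through \eqref{identification}.

We match these extra unknowns with as many extra boundary conditions. On $\{\rho\ge2\}$, use the orthonormal coframe
\[
e^\rho=d\rho,\qquad e^\theta=e^c\rho^{p_0}d\theta,\qquad e^t=\rho^qdt,\qquad e^y=\rho^Pdy .
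\]
The reflections in $t$ and $\theta$ show that an invariant tensor has the form
\begin{equation}\label{frame}
h=h_{\rho\rho}(e^\rho)^2+h_{\theta\theta}(e^\theta)^2+h_{tt}(e^t)^2+\langle h_{yy}e^y,e^y\rangle+2\langle h_{\rho y},e^y\rangle\cdot e^\rho ,
\end{equation}
with coefficients depending only on $(\rho,y)$. Define
\[
\mathcal N(h)=\frac1{|T|}\int_T\partial_\rho\big(h_{yy},\,h_{tt},\,h_{\rho\rho}+h_{\theta\theta}\big)\Big|_{\rho=R}\,dy .
\]
As $P$ commutes with $F$, the first entry commutes with $F$ too, so $\mathcal N(h)\in\cA$. When $m\ge3$ we set $\mathcal N=0$. Let $\mathcal X_R$ be the space of invariant $C^{2,1/2}$ symmetric tensors on $M_R$ with $h=0$ on $\partial M_R$ and $\mathcal N(h)=0$.

\begin{prop}\label{linear}
There are $\ep_0,R_0,C>0$ with the following property. If $\ep,|a|\le\ep_0$ and $R\ge R_0$, then for each invariant $C^{0,1/2}$ symmetric tensor $f$ on $M_R$ there is a unique $(h,\lambda)\in\mathcal X_R\times\cA$ with $Lh-\chi_0\lambda=f$. It satisfies
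\[
\|h\|_{2,\alpha}+|\lambda|\le C\|f\|_{0,\alpha+2}.
\]
\end{prop}

\begin{proof}
With the Dirichlet condition, $\nabla^*\nabla$ is an isomorphism on invariant tensors, and $2L$ is a compact perturbation of it. So $(h,\lambda)\mapsto(Lh-\chi_0\lambda,\mathcal N(h))$ is Fredholm of index zero, and it suffices to prove the estimate.

Suppose that it fails. Then there are $\ep_i\to0$, $a_i\to0$, $R_i\to\infty$ and $(h_i,\lambda_i)\in\mathcal X_{R_i}\times\cA$ with
\[
\|h_i\|_{2,\alpha}+|\lambda_i|=1,\qquad \|Lh_i-\chi_0\lambda_i\|_{0,\alpha+2}\to0 .
\]
We pass to subsequences freely.

\begin{claim}\label{middle}
We have $\lambda_i\to0$, and $h_i\to0$ locally uniformly over $\Sigma\setminus\{0\}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{middle}]
The components of $h_i$ in the coordinates $(t,x)$ do not depend on $t$. They converge in $C^2_{\rm loc}(\Sigma\setminus\{0\})$, and $\lambda_i\to\lambda$. The limit satisfies, componentwise,
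\[
-\tfrac12\Delta h=\chi_0\lambda,\qquad |h|+s|\nabla h|\le Cs^{-\alpha}.
\]
The singularity at $0$ is removable. If $m=2$, the hypersurface $\{\rho=\rho_1\}$ has area $O(\rho_1)$, so the flux of $\nabla h$ through it is $O(\rho_1^{-\alpha})$. Integrating the equation over $\Sigma$ gives $\lambda=0$. If $m\ge3$, then $\lambda=0$ by definition. In both cases $h$ is harmonic and tends to zero, so it vanishes.
\end{proof}

By \eqref{schauder} and the claim, there are points $p_i$ and a number $c_1>0$ such that $s_i^\alpha|h_i(p_i)|\ge c_1$, where $s_i=s(p_i)$ tends to $0$ or to $\infty$. Rescaling at a length $l_i$ will mean replacing $\bar g$ by $l_i^{-2}\bar g$ and $h_i$ by $l_i^{\alpha-2}h_i$. In each case below, the rescaled tensors converge in $C^2_{\rm loc}$ to a non-zero solution of $\Delta_Lh=0$, and we derive a contradiction.

\medskip
{\bf Case 1.} \emph{The ratio $s_i/\ep_i$ is bounded.}

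\smallskip\noindent
Rescale at length $\ep_i$. The limit lives on $(S,g_S)$ and is $O(r^{-\alpha})$. It is invariant under $\Orth(2)$ and under $x\mapsto-x$. It vanishes by Proposition~\ref{nondeg}.

\medskip
{\bf Case 2.} \emph{We have $s_i\to0$ and $s_i/\ep_i\to\infty$.}

\smallskip\noindent
Rescale at length $s_i$. The components of the limit are harmonic functions on $\R^{n-1}\setminus\{0\}$ bounded by $Cr^{-\alpha}$. They extend across $0$ and tend to zero at infinity, so they vanish.

\medskip
{\bf Case 3.} \emph{We have $s_i\to\infty$.}

\smallskip\noindent
If $R_i/s_i\to\infty$, take $l_i=s_i$ and $J=(0,\infty)$. If $R_i/s_i$ is bounded, take $l_i=R_i$ and $J=(0,1]$. In the second situation the convergence holds up to the boundary.

Assume first that $m\ge3$. The rescaled tori shrink to a point. So the components of the limit are harmonic functions on $\{z\in\R^m:|z|\in J\}$ bounded by $C\rho^{-\alpha}$. Since $\alpha<m-2$, they extend across $0$. They vanish at infinity or on the unit sphere, hence everywhere.

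Assume now that $m=2$. We work on the universal cover of $\{\rho\ge2\}$, in the new coordinates
\[
l_i^{-1}\rho,\qquad e^cl_i^{\,p_0-1}\theta,\qquad l_i^{\,q-1}t,\qquad l_i^{\,P-\mathrm{Id}}y ,
\]
where $P,q,c,p_0$ are those of $a_i$. We denote them again by $(\rho,\theta,t,y)$. The rescaled metric is $d\rho^2+\rho^{2p_0}d\theta^2+\rho^{2q}dt^2+\langle\rho^{2P}dy,dy\rangle$. It converges smoothly on compact subsets of $J\times\R^{n-1}$ to
\[
d\rho^2+\rho^2d\theta^2+dt^2+|dy|^2 .
\]
The coefficients in \eqref{frame} are periodic under $l_i^{\,P-\mathrm{Id}}\Lambda$, and this lattice has a basis tending to zero. Their limits therefore depend only on $\rho$. They are bounded by $C\rho^{-\alpha}$. The coefficient $h_{\rho y}$ is odd in $y$, so its limit is zero.

Let $\phi$ be $h_{tt}$, $h_{\rho\rho}+h_{\theta\theta}$ or an entry of $h_{yy}$, and let $\phi_2=h_{\rho\rho}-h_{\theta\theta}$. The equation $\nabla^*\nabla h=0$ becomes
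\[
(\rho\partial_\rho)^2\phi=0,\qquad (\rho\partial_\rho)^2\phi_2=4\phi_2 .
\]
Thus $\phi$ is a combination of $1$ and $\log\rho$. The bound near $0$ shows that $\phi_2$ is a multiple of $\rho^2$. If $J=(0,\infty)$, both functions vanish because they decay at infinity. If $J=(0,1]$, the Dirichlet condition gives $\phi(1)=\phi_2(1)=0$, and $\mathcal N(h_i)=0$ gives $\partial_\rho\phi(1)=0$. Again both functions vanish.
\end{proof}

\subsection{Choice of the exponents}
When $m=2$, set
\[
a_*=\frac{|S^{n-2}|}{4\pi|T|}\,(-\mathrm{Id},\,\nu,\,-1)\in\cA .
\]
When $m\ge3$, set $a_*=0$. From now on, $a$ belongs to the ball $\mathcal B_\ep=\{|a-\eta a_*|\le\eta\}$ of $\cA$.

\begin{lem}\label{reduction}
For $\ep$ small, $R\ge R_0$ and $a\in\mathcal B_\ep$, there is $(h,\lambda)\in\mathcal X_R\times\cA$ with
\[
\Phi(h)=\chi_0\lambda,\qquad \|h\|_{2,\alpha}+|\lambda|\le C\eta .
\]
For fixed $\ep$ and $R$, the element $\lambda=\lambda_{\ep,R}(a)$ depends continuously on $a$.
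\end{lem}

\begin{proof}
Send $h\in\mathcal X_R$ to the first component of the solution of
\[
L\tilde h-\chi_0\lambda=-E-Q(h)
\]
given by Proposition~\ref{linear}. We have $\ep^{-\alpha}\eta=\ep^{\nu-\alpha}\to0$. By \eqref{error} and \eqref{quadratic}, this map is a contraction of a ball of radius $C\eta$ when $\ep$ is small, uniformly in $R$ and $a$. For fixed $\ep$ and $R$, the operators $\Phi$ and $\mathcal N$ depend smoothly on $a$ as maps between H\"older spaces on the compact manifold $M_R$. The fixed point is therefore continuous in $a$.
\end{proof}

If $m\ge3$ there is nothing left to adjust. For $m=2$ we compute $\lambda$ to leading order.

\begin{prop}\label{obstruction}
Assume $m=2$. As $\ep\to0$ and $R\to\infty$,
\[
\sup_{a\in\mathcal B_\ep}\ \eta^{-1}\big|\lambda_{\ep,R}(a)+2\pi|T|\,(a-\eta a_*)\big|\longrightarrow0 .
\]
\end{prop}

\begin{proof}
It is enough to consider sequences $\ep_i\to0$, $R_i\to\infty$ and $a_i\in\mathcal B_{\ep_i}$ along which
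\[
a_i/\eta_i\to\hat a=(\hat P,\hat q,\hat c),\qquad \lambda_i/\eta_i\to\hat\lambda,\qquad h_i/\eta_i\to\hat h\quad\text{in }C^2_{\rm loc}(\Sigma\setminus\{0\}).
\]
By \eqref{quadratic}, $Q(h_i)/\eta_i\to0$. Put $D=\langle\hat P\,dy,dy\rangle+\hat q\,dt^2$. Differentiating the definition of $E$ at $(\eta,a)=0$, we find that $E/\eta_i$ converges to $E_1+E_2+E_3$, where
\begin{align*}
E_1&=d\Ric\big(\chi_1r^{-\nu}(dr^2-dt^2)\big),\\
E_2&=d\Ric\big(2\chi_2\log\rho\cdot D\big)+(\tr D)\,\delta^*(\chi_2\,d\rho/\rho),\\
E_3&=d\Ric\big(2\hat c\,\chi_2\,\rho^2d\theta^2\big).
\end{align*}
The operators are those of $g_0$, applied on $\Sigma\setminus\{0\}$, and each $E_j$ has compact support there. The limit equation is
\[
-\tfrac12\Delta\hat h+E_1+E_2+E_3=\chi_0\hat\lambda .
\]
As in Claim~\ref{middle}, $\hat h$ extends across $0$ and has no flux at infinity. Hence $\hat\lambda=\sum_j\int_\Sigma E_j\,dx$, where Cartesian components are integrated. Note that $d\Ric$ or $\delta^*$ of a tensor with compact support in $\Sigma\setminus\{0\}$ has integral zero.

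For $E_1$, write
\[
r^{-\nu}(dr^2-dt^2)=r^{-\nu}W+\delta^*\xi_0,\qquad W=\tfrac1\nu|dx|^2-dt^2,\qquad \xi_0=-\tfrac1\nu r^{1-\nu}dr .
\]
The term $\delta^*\xi_0$ does not contribute, since $d\Ric\circ\,\delta^*=0$ and $\chi_1\delta^*\xi_0-\delta^*(\chi_1\xi_0)$ has compact support in $\Sigma\setminus\{0\}$. As $\tr W=2/\nu$, we have $\beta(r^{-\nu}W)=0$, so $\beta(\chi_1r^{-\nu}W)$ has compact support there too. By \eqref{identities} and the divergence theorem,
\[
\int_\Sigma E_1\,dx=-\tfrac12W\int_{\Sigma\setminus\{0\}}\Delta(\chi_1r^{-\nu})\,dx=-\tfrac\nu2|S^{n-2}|\,W=2\pi|T|\,a_* .
\]

For $E_2$, we have $\beta(2\chi_2\log\rho\cdot D)=(\tr D)\,d(\chi_2\log\rho)$. Therefore
\[
E_2=-\Delta(\chi_2\log\rho)\,D-(\tr D)\,\delta^*(\log\rho\,d\chi_2),\qquad \int_\Sigma E_2\,dx=-2\pi|T|\,D .
\]

Finally, $E_3$ is $|dz|^2$ times the variation of Gauss curvature along a family of metrics on $\R^2$. These metrics are conical at infinity, and the cone angle varies at the rate $2\pi\hat c$. By Gauss--Bonnet,
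\[
\int_\Sigma E_3\,dx=-2\pi|T|\,\hat c\,|dz|^2 .
\]
Adding the three terms gives $\hat\lambda=-2\pi|T|(\hat a-a_*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm B}]
Suppose $m=2$. For $\ep$ small and $R$ large, Proposition~\ref{obstruction} shows that the continuous map
\[
a\longmapsto a+\frac{\lambda_{\ep,R}(a)}{2\pi|T|}
\]
sends $\mathcal B_\ep$ to itself. By Brouwer's theorem there is $a_{\ep,R}$ with $\lambda_{\ep,R}(a_{\ep,R})=0$. The same proposition gives $\eta^{-1}a_{\ep,R}\to a_*$ as $\ep\to0$ and $R\to\infty$. If $m\ge3$, take $a_{\ep,R}=0$. In both cases we have a solution of $\Phi(h)=0$ on $M_R$ with $\|h\|_{2,\alpha}\le C\eta$.

Fix $\ep$ and let $R\to\infty$. Along a subsequence, the parameters converge to some $a_\ep$ and the solutions converge in $C^2_{\rm loc}$. We have $a_\ep=\eta a_*+o(\eta)$. For this parameter we obtain an invariant tensor $h$ on $M$ with
\begin{equation}\label{final}
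\Phi(h)=0,\qquad \|h\|_{2,\alpha}\le C\eta,\qquad \|h\|_{2,0}\le C\ep^{\nu-\alpha}.
\end{equation}
Since $h$ is uniformly small, the equation is elliptic and $h$ is smooth. The metric $g_\ep=\bar g+h$ is uniformly equivalent to $\bar g$, hence complete.

The one-form $\xi=\zeta+\beta_{\bar g}h$ is $O(\rho^{-1})$ and satisfies $\Ric(g_\ep)+\delta^*_{g_\ep}\xi=0$. By Lemma~\ref{no soliton}, $\xi=0$ and $g_\ep$ is Ricci flat. Moreover,
\[
|b|\,\rho^{-1}=|\zeta|=|\beta_{\bar g}h|=O(\rho^{-1-\alpha})
\]
at infinity, so $b=0$. When $m=2$, this is the linear Kasner relation, and the quadratic one holds by the definition of $p_0$. The asymptotics and the convergence near the horizon follow from \eqref{final}.
\end{proof}

\subsection{The universal cover and its quotients}

\begin{proof}[Proof of Theorem~\ref{thm A}]
We realize $\Gamma$ as a discrete cocompact group of isometries acting freely on $\R^k$.

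\medskip
{\bf Step 1.} \emph{Choice of the lattice.}

\smallskip\noindent
Let $\Lambda_0$ be the translation subgroup of $\Gamma$, and let $F_0$ be its point group, of order $N$. For each $A\in F_0$, choose an element $y\mapsto Ay+v_A$ of $\Gamma$. Then $v_{AB}\equiv v_A+Av_B$ modulo $\Lambda_0$. Summing over $B$ and putting $y_0=\frac1N\sum_Bv_B$, we get
\[
Ay_0+v_A-y_0\in\tfrac1N\Lambda_0 .
\]
Take $y_0$ as the origin and set $\Lambda=\frac1N\Lambda_0$. Then $\Gamma\subset\Lambda\rtimes F$. After a dilation, the non-zero vectors of $\Lambda$ have length greater than $2$. Let $(M,g_\ep)$ be given by Theorem~\ref{thm B}. Its curvature is bounded, by the asymptotics.

\medskip
{\bf Step 2.} \emph{The fundamental group.}

\smallskip\noindent
As $\dim\Sigma\ge3$, removing a ball from $\Sigma$ does not change its fundamental group. By van Kampen's theorem, the surgery kills exactly the circle factor, and $\pi_1(M)=\Lambda$. Let $\Omega\subset\R^k\times\R^m$ be the complement of the open balls of radius $\ep$ centered at the points of $\Lambda\times\{0\}$. The universal cover $\widetilde M$ is $S^1\times\Omega$ with the circles over $\partial\Omega$ collapsed.

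Since $g_\ep$ is $F$-invariant, $\Lambda\rtimes F$ acts isometrically on $\widetilde M$, and the projection $\widetilde M\to\R^k$ is equivariant. So $\Gamma$ acts freely and properly discontinuously on $\widetilde M$. We set $M_\Gamma=\widetilde M/\Gamma$.

\medskip
{\bf Step 3.} \emph{Holonomy.}

\smallskip\noindent
By \eqref{schw}, the curvature operator of $g_S$ at the horizon is diagonal. Its eigenvalues are $\nu(\nu+1)/2$ on the normal plane, $-\nu/2$ on mixed planes and $1$ on planes tangent to the horizon. It is therefore invertible. By Theorem~\ref{thm B}(1), so is the curvature operator of $g_\ep$ at the horizon when $\ep$ is small. Its image lies in the holonomy algebra, which must be all of $\mathfrak{so}(n)$. Hence $\widetilde M$ is irreducible, and by the splitting theorem \cite{CG} it contains no line.

\medskip
{\bf Step 4.} \emph{Homology.}

\smallskip\noindent
Let $H_v\subset\widetilde M$ be the horizon over $v\in\Lambda$. For $v\ne0$, choose an embedded arc in $\Omega$ from $H_0$ to $H_v$, radial near its ends and otherwise disjoint from $\partial\Omega$. Its preimage in $\widetilde M$ is a $2$-sphere $C_v$. This sphere meets $H_v$ transversally in one point, and it is disjoint from $H_w$ for $w\ne0,v$. So $C_v\cdot H_w=\pm\delta_{vw}$ for $v,w\ne0$. The classes $[C_v]$, for $v\ne0$, are therefore linearly independent, and so are the classes $[H_v]$.

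\medskip
{\bf Step 5.} \emph{The converse.}

\smallskip\noindent
Suppose $n\le k+2$. After passing to a finite cover, the manifold has fundamental group $\Z^k$, so $b_1\ge n-2$. If it is compact, its universal cover splits off $\R^k$ by \cite{CG}. If it is open, then by the results of Anderson and Ye stated in the introduction it is flat, or its universal cover splits off $\R^{n-2}$. The remaining factor is Ricci flat of dimension at most two, hence flat.
\end{proof}

\begin{rem}\label{rem lorentz}
By $\Orth(2)$-invariance, the metric of $\widetilde M$ has the form $U^2dt^2+g_\Omega$ away from the horizons. It is Ricci flat exactly when
\[
U\Ric(g_\Omega)=\Hess U,\qquad \Delta U=0 .
\]
These are also the vacuum Einstein equations for $-U^2dt^2+g_\Omega$. The function $U$ vanishes precisely on $\partial\Omega$, and smoothness of the Riemannian metric gives $|dU|=\nu/(2\ep)$ there. So every lattice of rank $1\le k\le n-3$ is the period lattice of a static vacuum spacetime of dimension $n$. It has one spherical non-degenerate horizon per period, no conical singularity, and a metrically complete static slice.
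\end{rem}

\end{document}
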